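\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb, amsthm, amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Th}{Th}

\def\CM{\mathcal{M}}
\def\CF{\mathcal{F}}
\def\CH{\mathcal{H}}
\def\CK{\mathcal{K}}
\def\CD{\mathcal{D}}
\def\sd{\mathbin{\triangle}}

\begin{document}

\title{Linear orders in minimal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a minimal group, in any language, with a definable partial
order having an infinite chain. We prove that $G$ is the union of a
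definable chain of finite subgroups, and so interprets $(\omega,<)$,
unless possibly $G$ has both prime exponent and the independence
property. In all cases $G$ is the union of a definable directed family
of finite subgroups. In particular $G$ is a torsion group, which
answers a question of Krupi\'nski, Tanovi\'c and Wagner.
\end{abstract}

\maketitle

\section{Background}

\subsection{Introduction}

A definable partial order with infinite chains says little about a
structure, whereas a definable linear order often leads to a
classification. It is therefore useful to know when the first can be
improved to the second. Hasson and Onshuus \cite{HO} did this for
structures definable in o-minimal theories. Tanovi\'c \cite{Tan} asked
whether it can always be done in a minimal structure. We study his
question for groups.

\begin{definition}
Let $M$ be an infinite structure.
\begin{enumerate}
\item $M$ is \emph{minimal} if every subset of $M$ definable with
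parameters from $M$ is finite or cofinite.
\item $M$ is \emph{ordered} if there is a definable strict partial
order on $M$ with an infinite chain.
\item $M$ is \emph{almost linear} if this order can be chosen so that
incomparability is an equivalence relation.
\end{enumerate}
\end{definition}

Groups and fields may carry additional structure, and the order is not
assumed to respect the algebraic operations. An example of an ordered
minimal group is the Pr\"ufer group $\mathbb Z(p^\infty)$, with
elements compared by their orders.

Krupi\'nski, Tanovi\'c and Wagner \cite{KTW} classified the almost
linear minimal groups. They are valued groups, and are either
elementary abelian or finite sums of copies of a single Pr\"ufer group.
The same authors asked whether every ordered minimal group is a torsion
group, and whether it is in fact almost linear
\cite[Questions 1--3]{KTW}. As far as we know, both questions have
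remained open, even for expansions of $(\mathbb Q,+)$. The most recent
work on Tanovi\'c's question is by Jagiella \cite{Jag}. He shows that
the linear order, when it exists, is essentially unique and is
definable from the partial order, but he leaves its existence open.

Our main result is the following.

\begin{theorem}\label{main}
Let $G$ be an ordered minimal group. Assume that $G$ does not have
prime exponent, or that $\Th(G)$ is dependent (NIP). Then $G$ is the
union of a definable chain of finite subgroups. In particular $G$ is
almost linear.
\end{theorem}

So under either hypothesis the classification in \cite[Section 4]{KTW}
applies to all ordered minimal groups. Our second result needs neither
hypothesis, and answers the torsion question in full.

\begin{theorem}\label{subgroups}
Let $G$ be an ordered minimal group. There is a definable family of
finite subgroups of $G$ such that every finite subset of $G$ lies in
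one of them. In particular $G$ is a torsion group.
\end{theorem}

The proofs also show that an ordered minimal group is either elementary
abelian or isomorphic to $\mathbb Z(p^\infty)^n$. Both kinds occur
\cite[Section 4]{KTW}. The questions of \cite{KTW} were motivated by
minimal fields, and we record the consequence for these in Corollary
\ref{fields}. We do not settle almost linearity for groups that have
both prime exponent and the independence property, nor Tanovi\'c's
question for structures without a group.

The proof of Theorem \ref{main} has a parallel in \cite[Section 3]{HO}. There
a partial order is replaced by a new one, obtained by comparing its
cones. Linearity then follows from minimality together with the
finiteness of a combinatorial invariant, the number of sign changes of
a cone along a line. We also compare cones, but our invariant is the
breadth of a family of subgroups, as in the Baldwin--Saxl lemma
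\cite{BS}. The new point is that in a minimal group each comparison
lowers the breadth. The proof of Theorem \ref{subgroups} uses a
different idea, the coding of finite sequences by best approximations.
We take it from the work of Hieronymi \cite{Hie} and of Fornasiero and
Hieronymi \cite{FH} on ordered fields, with a space of subsets of $G$
in place of the real line.

\bigskip
\noindent In Section \ref{recurrence} we show that an externally
definable subset of $G$ with finitely many periods cannot be recurrent
under translation. In Section \ref{finding} we use this to construct
sets with many periods, and Theorem \ref{subgroups} follows. Section
\ref{linear} contains the induction on breadth and the proof of Theorem
\ref{main}.

\subsection{Minimal groups and scales}

We will need to pass to quotients by finite subgroups, so we fix a
structure $\CM$ and let \emph{definable} mean definable in $\CM^{eq}$
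with parameters. Throughout, $G$ is an infinite definable group that is
minimal and ordered with respect to this notion of definability. For
the theorems above, take $\CM=G$. A \emph{definable family} is a
uniformly definable one.

\begin{fact}[Reineke \cite{Rei}]\label{reineke}
A minimal group is abelian, and it either has prime exponent or is
divisible.
\end{fact}

We write $G$ additively. A proper definable subgroup has infinite
complement, so it is finite. A definable set $X\subseteq G$ is infinite
if and only if $X+X=G$. Hence the quantifier $\exists^\infty x$, with
$x$ ranging over $G$, preserves definability (compare
\cite[Lemma 1.1]{KTW}).

\begin{lemma}\label{transfer}
Let $\theta(x_1,\dots,x_n)$ be a definable relation on $G$ such that
$\exists^\infty x_1\dots\exists^\infty x_n\,\theta$ holds. Let
$a_1,\dots,a_n\in G$ and let $W\subseteq G$ be finite. Then there are
$x_1,\dots,x_n\in G$ such that
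\[
\theta(x_1,\dots,x_n),\qquad \theta(x_1+a_1,\dots,x_n+a_n),
\]
and $x_i+a_i-x_j\notin W$ whenever $i\ne j$.
\end{lemma}

\begin{proof}
Let $\theta_k(x_1,\dots,x_k)$ be the definable relation
$\exists^\infty x_{k+1}\dots\exists^\infty x_n\,\theta$. By minimality,
a tuple satisfying $\theta_{k-1}$ extends to one satisfying $\theta_k$
by all but finitely many choices of the last coordinate. Choose the
$x_k$ in turn so that $\theta_k$ holds of both $(x_1,\dots,x_k)$ and
$(x_1+a_1,\dots,x_k+a_k)$, and so that the last condition holds for
$i,j\le k$. At each step only finitely many elements are excluded.
\end{proof}

\begin{definition}
A \emph{scale} is a definable strict partial order $<$ on $G$ such that
$U(s):=\{t\mid s\not<t\}$ is finite for every $s\in G$.
\end{definition}

The next lemma is essentially in \cite[Section 1]{KTW}.

\begin{lemma}
$G$ has a scale.
\end{lemma}

\begin{proof}
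Let $\prec$ be a definable order with an infinite chain. Each element
of the chain has infinitely many elements above it or infinitely many
below it. Reversing $\prec$ if necessary, we may assume that the
definable set $C:=\{x\mid \exists^\infty y\ x\prec y\}$ is infinite,
hence cofinite. Put $x<y$ if $y\in C$ and either $x\notin C$ or
$x\prec y$. By minimality this is a scale.
\end{proof}

We fix a scale $<$. The following properties are immediate.
\begin{enumerate}
\item[(S1)] $U(s)$ contains $s$ and is closed downwards. If $s<s'$ then
$U(s)\subseteq U(s')$.
\item[(S2)] Every finite subset of $G$ is contained in $U(y)$ for all
but finitely many $y$. In particular $G$ is countable.
\item[(S3)] If $d\in X\subseteq G$, then the minimal elements of $X$
are the minimal elements of $X\cap U(d)$. So they form a finite
nonempty set.
\end{enumerate}

We identify subsets of $G$ with points of the compact metrizable space
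$2^G$. A \emph{definable space} is the closure in $2^G$ of a definable
family. A set is \emph{externally definable} if it belongs to some
definable space. A set $A$ \emph{separates} $x$ and $y$ if it contains
exactly one of them. It is \emph{constant on} $X$ if it separates no
two points of $X$, and \emph{constant} if it is $\emptyset$ or $G$. Its
group of \emph{periods} is $\Per(A):=\{g\mid A+g=A\}$.

\section{Ruling out recurrence}\label{recurrence}

Call $A\subseteq G$ \emph{recurrent} if for every finite $E\subseteq G$
there are infinitely many $r$ such that $A-r$ and $A$ agree on $E$.

\begin{theorem}\label{norec}
If $A\subseteq G$ is externally definable and $\Per(A)$ is finite, then
$A$ is not recurrent.
\end{theorem}

Suppose that $A$ is a counterexample, in the closure of a definable
family $(A_c)$. From $A$ we will build an infinitely branching tree,
and use its branches to code all finite subsets of $G$. This will
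contradict minimality.

We first reduce to the case where $H:=\Per(A)$ is trivial. The group
$G/H$ is minimal. It has a scale, in which one coset is below another
if all its elements are below all elements of the other. The image of
$A$ in $G/H$ is recurrent and has no nonzero period. It lies in the
closure of the family $\{x+H\mid x+H\subseteq A_c\}$. So we may replace
$G$ by $G/H$ and assume that $\Per(A)=0$.

\subsection{A tree of approximations}

For $B\subseteq G$ and $t\ne t'$, let $M_B(t,t')$ be the set of minimal
elements of $(B-t)\sd(B-t')$. Put
\[
J_B(s):=\bigcup\{M_B(t,t')\mid t,t'\in U(s),\ t\ne t'\}.
\]
This set is finite, and $s<s'$ implies $J_B(s)\subseteq J_B(s')$.
Define
\[
t\lhd_B s\iff t<s \text{, and $B-t$ and $B-s$ agree on $J_B(t)$.}
\]
We drop the subscript when $B=A$. Since $\Per(A)=0$, every $M(t,t')$ is
nonempty.

\begin{claim}\label{tree}
The relation $\lhd$ is a strict partial order, and the predecessors of
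any element form a finite chain.
\end{claim}

\begin{proof}
Transitivity follows from the monotonicity of $J$. The predecessors of
$s$ lie in $U(s)$, so there are finitely many. Let $t\ne t'$ be two of
them. Then $A-t$, $A-s$ and $A-t'$ agree on $J(t)\cap J(t')$. If $t$
and $t'$ were $<$-incomparable, both would lie in $U(t)\cap U(t')$. We
would then have $M(t,t')\subseteq J(t)\cap J(t')$, which is impossible.
So we may assume $t<t'$. Then $J(t)\subseteq J(t')$, and $t\lhd t'$.
\end{proof}

\begin{claim}\label{branching}
Every $t\in G$ has infinitely many immediate $\lhd$-successors.
\end{claim}

\begin{proof}
Suppose that $t_1,\dots,t_k$ are all of them, where $k\ge0$. Choose
$m_j\in M(t,t_j)$, and note that $m_j\in J(t_j)$. By recurrence there
are infinitely many $s$ such that $A-s$ and $A-t$ agree on
$J(t)\cup\{m_1,\dots,m_k\}$. Take one with $t<s$. Then $t\lhd s$, so
$t_j\unlhd s$ for some $j$. Hence $A-t_j$, $A-s$ and $A-t$ all agree at
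$m_j$, contrary to the choice of $m_j$.
\end{proof}

\begin{claim}\label{local}
For every $s$ there is $c$ such that $\lhd_{A_c}$ and $\lhd$ coincide
on $\{t\mid t\le s\}$.
\end{claim}

\begin{proof}
For distinct $t,t'\in U(s)$ choose $d(t,t')\in(A-t)\sd(A-t')$, and let
$X$ be the union of the sets $U(d(t,t'))$. Choose $c$ such that $A_c$
and $A$ agree on the finite set $X+U(s)$. Then $A_c-t$ and $A-t$ agree
on $X$ for every $t\in U(s)$. By (S3),
$M_{A_c}(t,t')=M(t,t')\subseteq X$ for distinct $t,t'\in U(s)$. If
$t\le s$ then $U(t)\subseteq U(s)$, so $J_{A_c}(t)=J(t)\subseteq X$.
The claim follows.
\end{proof}

\subsection{Coding finite sets}

\begin{lemma}\label{nocoding}
No definable family contains all finite subsets of $G$.
\end{lemma}

\begin{proof}
Say that $y$ \emph{covers} $x$ if $x<y$ and nothing lies strictly
between them. By (S3), each element is covered by at least one element
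and by only finitely many. Since $<$ is well founded, there is a unique
$P\subseteq G$ such that
\[
y\in P\iff y\text{ covers no element of }P.
\]
For each $y$, the set $P\cap U(y)$ is the unique subset of $U(y)$
satisfying this recursion at all points of $U(y)$. So if some definable
family contains all finite sets, then $P$ is definable.

If $P$ is finite, then only finitely many elements cover an element of
$P$. All the others belong to $P$, which is absurd. If $P$ is cofinite,
choose $x$ above every element of $G\setminus P$. Then $x$ and any
element covering $x$ both lie in $P$, which is again absurd. This
contradicts minimality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{norec}]
Consider the definable family
\[
S(c,s):=\{x\mid 0\lhd_{A_c}x\unlhd_{A_c}s\}.
\]
Let $\theta_n(x_1,\dots,x_n)$ say that $\{x_1,\dots,x_n\}$ belongs to
it. Suppose that $0=s_0,s_1,\dots,s_n$ is a sequence in which each term
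is an immediate $\lhd$-successor of the preceding one. By Claims
\ref{tree} and \ref{local}, $S(c,s_n)=\{s_1,\dots,s_n\}$ for some $c$.
By Claim \ref{branching},
$\exists^\infty x_1\dots\exists^\infty x_n\,\theta_n$ holds.

Now let $a_1,\dots,a_n\in G$ be arbitrary, and choose $y$ such that all
$a_i$ lie in $U(y)$. Apply Lemma \ref{transfer} to $\theta_n$ with
$W=U(y)$. We obtain members $S=\{x_1,\dots,x_n\}$ and
$S'=\{x_1+a_1,\dots,x_n+a_n\}$ of the family such that
\[
(S'-S)\cap U(y)=\{a_1,\dots,a_n\},
\]
where $S'-S$ is the set of differences. The sets
$(S(c',s')-S(c,s))\cap U(y)$ therefore form a definable family
containing all finite sets, the empty set being obtained with $s=0$.
This contradicts Lemma \ref{nocoding}.
\end{proof}

\section{Finding finite subgroups}\label{finding}

In this section we prove Theorem \ref{subgroups}. The sets $U(y)$ are
finite and exhaust $G$, but they need not have any nonzero period. We
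first show that it is enough to find nonconstant externally definable
sets with many periods. We then obtain such sets from the $U(y)$.

\subsection{From periods to subgroups}

\begin{lemma}\label{periods}
Let $\Omega$ be a definable space. There is a definable family $\CH$ of
finite subgroups with the following property: if $A\in\Omega$ is
nonconstant, then every finite subset of $\Per(A)$ lies in a member of
$\CH$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the closure of $(A_c)$. Consider the definable family
of finite sets
\[
X(c,y,y'):=\{x\in U(y)\mid A_c\text{ separates no pair $w,w+x$ with }
w\in U(y')\}.
\]
For $X$ in this family and $a,b\in G$, let $H(a,b,X)$ be the
intersection of the groups $\Per(B)$, taken over all $B\in\Omega$ that
separate $a$ and $b$ and satisfy $X\subseteq\Per(B)$.

By (S2) and the compactness of $\Omega$, we have $x\notin H(a,b,X)$ if
and only if there is $z$ such that for every $y''$ some $A_{c'}$
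\begin{itemize}
\item separates $a$ and $b$,
\item separates $z$ and $z+x$, and
\item separates no pair $w,w+x'$ with $w\in U(y'')$ and $x'\in X$.
\end{itemize}
So the subgroups $H(a,b,X)$ form a definable family. Let $\CH$ consist
of the finite ones.

Let $A\in\Omega$ separate $a$ and $b$, and fix $y$. Choose $y'$ such
that for each $x\in U(y)\setminus\Per(A)$, the set $A$ separates some
pair $w,w+x$ with $w\in U(y')$. Choose $c$ such that $A_c$ and $A$
agree on $U(y')\cup(U(y')+U(y))$. Then $X:=X(c,y,y')$ equals
$\Per(A)\cap U(y)$, and
\[
X\subseteq H(a,b,X)\subseteq\Per(A).
\]
As $b-a\notin\Per(A)$, the definable subgroup $H(a,b,X)$ is proper,
hence finite. Since $y$ was arbitrary, the lemma follows from (S2).
\end{proof}

The main step is the next proposition.

\begin{proposition}\label{manyperiods}
Assume that every nonconstant externally definable set has only
finitely many periods. Then there is a definable space $\Omega^*$ such
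that every finite subset of $G$ is contained in $\Per(B)$ for some
nonconstant $B\in\Omega^*$.
\end{proposition}

The proof occupies the next two subsections. We keep the hypothesis of
the proposition and suppose that its conclusion fails. That is:
\begin{itemize}
\item[($*$)] For every definable space there is a finite set $Q\ni0$
that is not contained in $\Per(B)$ for any nonconstant $B$ in the
space.
\end{itemize}

\subsection{Isolating a centre}

A \emph{block map} is a map $D:2^G\to2^G$ of the form
\[
D(A)=\{z\mid (A-z)\cap F\in\CD\},
\]
where $F$ is a finite set and $\CD$ is a collection of subsets of $F$
with $F\in\CD$ and $\emptyset\notin\CD$. Block maps are continuous,
commute with translations and fix the two constant sets. They include
the identity and are closed under composition. The image of a definable
space under a block map is a definable space.

Let $\Omega$ be the closure of the family of all sets $U(y)-z$. Call a
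closed translation invariant set $Z\subseteq\Omega$ \emph{large} if for
every block map $D$ there is $A\in Z$ with $D(A)$ nonconstant.

\begin{claim}
There is a minimal large set.
\end{claim}

\begin{proof}
The space $\Omega$ is large. Indeed, let $D$ be given by $F$ and $\CD$,
and choose $y$ with $F\subseteq U(y)$. Then $D(U(y))$ contains $0$ and
is contained in the finite set $U(y)-F$.

For a block map $D$, let $Q$ be given by ($*$) for the space
$D(\Omega)$. If $A\in\Omega$ and $D(A)$ is nonconstant, then some
$q\in Q$ is not a period of $D(A)$. So some translate of $A$ lies in
the closed set
\[
\{A'\in\Omega\mid D(A')\text{ is not constant on }Q\}.
\]
Thus every large set meets this closed set. By compactness the
intersection of a chain of large sets is large, and Zorn's lemma
applies.
\end{proof}

We fix a minimal large set $Z$.

\begin{claim}\label{wandering}
There are a nonempty relatively open $O\subseteq Z$ and a finite
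$E\subseteq G$ such that $r\in E$ whenever $A$ and $A-r$ both lie in
$O$.
\end{claim}

\begin{proof}
Suppose not. For finite $E$, let $Z_E$ be the set of $A\in Z$ such that
$A-r$ and $A$ agree on $E$ for some $r\notin E$. This set is open in
$Z$. It is also dense. Indeed, any nonempty open subset of $Z$ contains
a nonempty open $O$ whose members all agree on $E$, and by our
supposition $O$ meets $Z_E$.

The nonconstant members of $Z$ form a nonempty open subset of $Z$, and
there are countably many sets $E$. By the Baire category theorem, some
nonconstant $A\in Z$ lies in every $Z_E$. This $A$ is recurrent, and
$\Per(A)$ is finite by hypothesis. This contradicts Theorem
\ref{norec}.
\end{proof}

Let $Z'$ be the set of $A\in Z$ with no translate in $O$. It is closed,
translation invariant and properly contained in $Z$, so it is not
large. Fix a block map $D$ such that $D(A)$ is constant for every
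$A\in Z'$, and put $\CK:=D(O)$. The next claim says that the members of
$\CK$ are locally constant away from a common centre at $0$.

\begin{claim}\label{centre}
For every finite $V\subseteq G$ with $0\in V$ there is a finite $F$
such that each $B\in\CK$ is constant on $z+V$ for all $z\notin F$.
\end{claim}

\begin{proof}
The set $Y:=\{A\in Z\mid D(A)\text{ is not constant on }V\}$ is compact
and disjoint from $Z'$. So there is a finite $R$ such that every
$A\in Y$ satisfies $A-r\in O$ for some $r\in R$. Let $A\in O$, and
suppose that $D(A)$ is not constant on $z+V$. Then $A-z\in Y$, so
$A-z-r\in O$ for some $r\in R$. By Claim \ref{wandering}, $z+r\in E$.
We may therefore take $F=E-R$.
\end{proof}

\begin{claim}\label{bothsides}
For every finite $F$, some $B\in\CK$ is not constant on $G\setminus F$.
\end{claim}

\begin{proof}
Every member of $D(Z)$ is constant or is a translate of a member of
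$\CK$. So if the claim fails for $F$, each member of $D(Z)$ differs
from a constant set in at most $|F|$ points. Let $D'$ be the block map
given by majority vote on a set of $2|F|+1$ points. Then $D'(D(A))$ is
constant for every $A\in Z$, contradicting the largeness of $Z$.
\end{proof}

\subsection{Erasing the centre}

We now combine a member of $\CK$ with a reflected copy of itself, so
that each copy hides the centre of the other.

\begin{proof}[Proof of Proposition \ref{manyperiods}]
Let $(B_c)$ be a definable family with closure $D(\Omega)$. Let
$\Omega^*$ be the closure of the definable family of all sets
\[
B_c,\qquad B_c\cup(u-B_c),\qquad B_c\cap(u-B_c)\qquad(u\in G).
\]
Then $\Omega^*$ contains $B$, $B\cup(u-B)$ and $B\cap(u-B)$ for all
$B\in\CK$ and $u\in G$. Fix a finite set $V=-V$ containing $0$. We will
find a nonconstant member of $\Omega^*$ having all elements of $V$ as
periods. Since $V$ is arbitrary, this contradicts ($*$).

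Let $F$ be given by Claim \ref{centre} for $V$. We may assume that
$0\in F$. Put $W:=V+V-F$. Apply Claim \ref{centre} to $W$, and then
Claim \ref{bothsides} to the resulting finite set. We obtain $B\in\CK$
and $t,t'\in G$ with
\[
t+W\subseteq B,\qquad (t'+W)\cap B=\emptyset .
\]
Let $u\in t+V$, so that $u+V-F\subseteq B$. We check that
$C_u:=B\cup(u-B)$ is constant on $z+V$ for every $z\in G$.
\begin{itemize}
\item If $z\in F$, then $u-(z+V)\subseteq B$, so $z+V\subseteq u-B$.
\item If $u-z\in F$, then $z+V\subseteq u+V-F\subseteq B$.
\item Otherwise $B$ is constant on $z+V$ and on $u-z+V=u-(z+V)$. So
both $B$ and $u-B$ are constant on $z+V$.
\end{itemize}
Hence $V\subseteq\Per(C_u)$. The same argument, applied to
$G\setminus B$ and $t'$, shows that $V\subseteq\Per(C')$ for
$C':=B\cap(t'-B)$.

We have $C_u\ne\emptyset$ and $C'\ne G$. So we are done unless
$C'=\emptyset$ and $C_u=G$ for every $u\in t+V$. Assume this is the
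case. If $b\in B$, then $t'-b\notin B$, so $t'-b\in u-B$, and therefore
$b+u-t'\in B$. Thus
\[
B+(u-t')\subseteq B\qquad\text{for all }u\in t+V.
\]
By Claim \ref{centre}, $B\sd(B+g)$ is finite for every $g\in G$. So
\[
\iota(g):=|B\setminus(B+g)|-|(B+g)\setminus B|
=\sum_{z\in G}\bigl(1_B(z)-1_{B+g}(z)\bigr)
\]
defines a homomorphism $\iota:G\to\mathbb Z$. It is zero by Fact
\ref{reineke}. The inclusions above are therefore equalities, and
$t-t'+V\subseteq\Per(B)$. Taking differences gives $V\subseteq\Per(B)$.
As $B$ is nonconstant, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{subgroups}]
If every nonconstant externally definable set has finitely many
periods, apply Lemma \ref{periods} to the space given by Proposition
\ref{manyperiods}.

Otherwise, let $A$ be nonconstant and externally definable with
$\Per(A)$ infinite. Let $\CH$ be given by Lemma \ref{periods} for a
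definable space containing $A$. Let $\theta_n(x_1,\dots,x_n)$ say that
some member of $\CH$ contains $x_1,\dots,x_n$. This holds of every
tuple from $\Per(A)$, so
$\exists^\infty x_1\dots\exists^\infty x_n\,\theta_n$ holds. Given
$a_1,\dots,a_n\in G$, Lemma \ref{transfer} provides elements $x_i$ and
$H,H'\in\CH$ with $x_i\in H$ and $x_i+a_i\in H'$ for all $i$. Then
every $a_i$ lies in $H+H'$. So the family $\{H+H'\mid H,H'\in\CH\}$ is
as required.
\end{proof}

\section{Interpreting a linear order}\label{linear}

It remains to turn a directed family of finite subgroups into a chain.
We measure the failure of linearity by an integer, and describe a
definable operation that lowers it.

\subsection{Preliminaries}

\begin{definition}
Let $\CF$ be a definable family of finite subsets of $G$, its members
being counted as sets.
\begin{enumerate}
\item $\CF$ is \emph{convergent} if it is infinite and each element of
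$G$ belongs to all but finitely many of its members.
\item An \emph{$r$-frame} in $\CF$ consists of $x_1,\dots,x_r\in G$ and
$F_1,\dots,F_r\in\CF$ such that $x_i\in F_j$ if and only if $i\ne j$.
\item The \emph{breadth} $\br(\CF)$ is the supremum of those $r$ such
that, for every finite $X\subseteq G$, there is an $r$-frame with
$X\subseteq F_1\cap\dots\cap F_r$.
\end{enumerate}
\end{definition}

Let $\CH$ be a family as in Theorem \ref{subgroups}. For $w\in G$ put
\[
H_w:=\bigcap\{H\in\CH\mid U(w)\subseteq H\}.
\]
This is a finite subgroup containing $U(w)$. By (S2), the family
$(H_w)_{w\in G}$ is convergent, and for every $x\in G$ the set
\[
N(x):=\{w\mid x\notin H_w\}
\]
is finite. Since the $H_w$ are subgroups, we have:
\begin{itemize}
\item[($\dagger$)] If $z=x_1+\dots+x_r$, then no $w$ belongs to exactly
one of the sets $N(z),N(x_1),\dots,N(x_r)$.
\end{itemize}

For a convergent family $\CF$ and $z\in G$, let $\cl_\CF(z)$ be the
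intersection of the members of $\CF$ containing $z$. The next lemma is
a variant of \cite[Lemma 3.1]{KTW}, with the same proof.

\begin{lemma}\label{sums}
Let $\CF$ be convergent and $r\ge1$. Only finitely many $z\in G$ can be
written as $x_1+\dots+x_r$ with $\cl_\CF(x_i)\subsetneq\cl_\CF(z)$ for
all $i$.
\end{lemma}

\begin{proof}
The set of such $z$ is definable. Suppose that it is cofinite, and let
$K$ be the subgroup generated by its complement. Since $G$ is an
abelian torsion group, $K$ is finite. Choose $z\notin K$ with
$|\cl_\CF(z)|$ least possible, and write $z=x_1+\dots+x_r$ as in the
statement. By the choice of $z$, each $x_i$ lies in $K$. So $z\in K$, a
contradiction.
\end{proof}

\subsection{Families of smaller breadth}

For a finite set $F\subseteq G$ put
\[
F':=\{x\mid N(x)\subseteq F\}=\bigcap_{w\notin F}H_w .
\]
This is a finite subgroup of $G$. If $\CF$ is convergent, then so is
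$\CF':=\{F'\mid F\in\CF\}$, because each $N(x)$ is finite.

\begin{proposition}\label{down}
Let $\CF$ be convergent and $r\ge2$. If $\br(\CF')\ge r$, then
$\br(\CF)\ge r+1$.
\end{proposition}

\begin{proof}
Fix a finite $X\subseteq G$. Let $Y$ be the union of $X$ and the
finitely many members of $\CF$ that do not contain $X$. Only finitely
many $F\in\CF$ fail to contain $Y$, so we can choose $e\in G$ lying in
none of the corresponding groups $F'$. Let $\Sigma$ be the finite set
given by Lemma \ref{sums} for $\CF'$ and $r$.

Take an $r$-frame $x_1,\dots,x_r,F_1',\dots,F_r'$ in $\CF'$ such that
every $F_i'$ contains $\Sigma\cup\{e\}$. Here $F_i\in\CF$, and
$Y\subseteq F_i$ by the choice of $e$. Put $z:=x_1+\dots+x_r$. Each
subgroup $F_j'$ omits exactly one summand, so it omits $z$. In
particular $z\notin\Sigma$.

\begin{claim}
There are $F_0\in\CF$ and $k\le r$ such that $z\in F_0'$ and
$x_k\notin F_0'$.
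\end{claim}

\begin{proof}
Otherwise $\cl_{\CF'}(x_i)\subseteq\cl_{\CF'}(z)$ for every $i$. The
inclusion is strict, since for $j\ne i$ the group $F_j'$ contains $x_i$
and omits $z$. So $z\in\Sigma$, a contradiction.
\end{proof}

Choose $w_0\in N(x_k)\setminus F_0$, and for $1\le i\le r$ choose
$w_i\in N(x_i)\setminus F_i$. We check that
$w_0,\dots,w_r,F_0,\dots,F_r$ is an $(r+1)$-frame in $\CF$.

Let $1\le i\le r$. For each $j\ne i$ with $1\le j\le r$ we have
$w_i\in N(x_i)\subseteq F_j$. We also have $w_i\notin N(x_j)$, because
$N(x_j)\subseteq F_i$. So ($\dagger$) gives $w_i\in N(z)\subseteq F_0$.

Now consider $w_0$. It lies in $N(x_k)$, and not in $N(z)$ because
$N(z)\subseteq F_0$. By ($\dagger$), $w_0\in N(x_l)$ for some $l\ne k$.
If $1\le j\le r$, then one of $k,l$ differs from $j$, and so
$w_0\in F_j$. Thus we have a frame.

Finally, $F_1,\dots,F_r$ contain $X$. The set $F_0$ contains $w_1$,
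which is outside $F_1$ and hence outside $Y$. By the definition of $Y$,
it follows that $F_0$ contains $X$ as well.
\end{proof}

\begin{theorem}\label{criterion}
If some convergent family has finite breadth, then $G$ is the union of
a definable chain of finite subgroups, and $G$ is almost linear.
\end{theorem}

\begin{proof}
By Proposition \ref{down}, applying the operation $\CF\mapsto\CF'$
sufficiently often, and at least once, gives a convergent family of
subgroups of breadth less than $2$. Two members that are incomparable
under inclusion yield a $2$-frame. So for some finite $X$, the members
containing $X$ form a chain. This chain is definable, its union is $G$,
and its order type is $\omega$.

Put $x\prec y$ if some member of the chain contains $x$ and omits $y$.
This is a definable strict partial order with an infinite chain. Two
elements are $\prec$-incomparable exactly when they lie in the same
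members, which is an equivalence relation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{criterion}, it is enough to bound the size of frames in
the family $(H_w)$. Let $x_1,\dots,x_r,F_1,\dots,F_r$ be such a frame.

Suppose first that $\Th(G)$ is dependent. For $I\subseteq\{1,\dots,r\}$,
the element $\sum_{i\in I}x_i$ belongs to $F_j$ if and only if
$j\notin I$. Since the formula $x\in H_w$ does not have the
independence property, $r$ is bounded. This is the argument of
\cite{BS}.

Suppose now that $G$ does not have prime exponent. By Fact
\ref{reineke} and Theorem \ref{subgroups}, $G$ is a divisible torsion
group. So it is the direct sum of its primary components $G_q$, each of
which is zero or infinite. Fix a prime $p$ with $G_p\ne0$, and consider
the definable set
\[
P:=\{x\mid \exists w\ (px\in H_w\wedge x\notin H_w)\}.
\]
For any $w$, an element of $G_p\setminus H_w$ of least order belongs to
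$P$. So $P$ is contained in no $H_w$, and is therefore infinite, hence
cofinite. If $q\ne p$ and $x\in G_q$, then $x$ is a multiple of $px$,
so $x\notin P$. Hence $G=G_p$. The subgroup $\{x\mid px=0\}$ is proper
and definable, so it has finite order $p^n$. Thus
$G\cong\mathbb Z(p^\infty)^n$.

Let $K$ be the finite $p$-group generated by $x_1,\dots,x_r$. No proper
subset of these elements generates $K$, so their images in $K/pK$ are
linearly independent over $\mathbb F_p$. Since
$|K/pK|=|\{x\in K\mid px=0\}|\le p^n$, we conclude that $r\le n$.
\end{proof}

\subsection{Further remarks}

The multiplicative group of an infinite field never has prime exponent,
so Theorem \ref{main} applies to it.

\begin{corollary}\label{fields}
No minimal field, of any characteristic, is ordered.
\end{corollary}

\begin{proof}
If $K$ is an ordered minimal field, then $K^\times$ with its induced
structure is an ordered minimal group. By Theorem \ref{main} it is
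almost linear. Placing $0$ below all other elements shows that $K$ is
almost linear. This is impossible by \cite[Theorem 3]{KTW}.
\end{proof}

This includes \cite[Conjecture 2]{KTW}, the case of characteristic
zero. By \cite[Theorem 1]{KTW} it has Podewski's conjecture as a
by-product. For earlier results on that conjecture see \cite{Wag} and
\cite[Section 5]{CFTY}.

The assumptions of Theorem \ref{main} were used only to bound the
breadth of one family. Proposition \ref{down} holds in every ordered
minimal group, but it gives nothing when the breadth is infinite. We
end with the two questions that our methods leave open.

\begin{enumerate}
\item Does every ordered minimal group of prime exponent have a
convergent family of finite breadth? By Theorem \ref{criterion}, a
positive answer would remove the assumptions from Theorem \ref{main}.

\item Is every dependent ordered minimal structure almost linear? In
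the proof above, the group operation is needed both to bound the
breadth and to lower it, and we know of no substitute for it in either
step.
\end{enumerate}

\end{document}
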